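\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Codimension two varieties not of general type]
{The degree of a smooth codimension two variety not of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smooth surfaces in $\PP^4$ and the smooth threefolds in $\PP^5$ that are not of general type have bounded degree in every characteristic, with an explicit bound independent of the field. This settles the Hartshorne--Lichtenbaum conjecture in positive characteristic. We also show that in characteristic zero or at least seven such a surface has degree at most $45$, which improves the bound $52$ of Decker and Schreyer.
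\end{abstract}

\maketitle

\section{Introduction}

Every smooth projective surface can be embedded in $\PP^5$, but few can be embedded in $\PP^4$. Hartshorne and Lichtenbaum conjectured that the smooth rational surfaces in $\PP^4$ form only finitely many families. Our aim is to prove this over an arbitrary algebraically closed field, and to lower the known bound for their degree.

The existing results are in characteristic zero. There one knows the following.
\begin{enumerate}
\item Smooth surfaces in $\PP^4$ that are not of general type have bounded degree (Ellingsrud and Peskine \cite{EP}).
\item The same is true of threefolds in $\PP^5$ (Braun, Ottaviani, Schneider and Schreyer \cite{BOSS}).
\end{enumerate}
For surfaces, Braun and Fl{\o}ystad \cite{BF} obtained the bound $105$ by means of generic initial ideals. Refinements of their method led to $66$ in \cite{BC} and to $52$ in \cite{DS}. The latter is the best published bound known to us, although the value $46$ was announced in a preprint of Cook. The known examples have degree at most $15$. This leaves two questions.

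\medskip
\noindent\textbf{Question 1}: Do (1) and (2) hold in positive characteristic, with bounds that do not depend on the characteristic?

\medskip
\noindent\textbf{Question 2}: How far can the bound $52$ be lowered?
\medskip

The difficulty in Question 1 is that several standard tools fail in characteristic $p$. Among them are Laudal's lemma \cite{Bo}, the strong stability of generic initial ideals, and Kodaira vanishing. We answer Question 1 completely and make progress on Question 2. Let $X\subset\PP^{n+2}$ be smooth of dimension $n$ and degree $d$, and not of general type.

\begin{itemize}
\item If $n=2$ or $3$, then $d\le1225$ in every characteristic (Theorem \ref{thm-all}).
\item If $n=2$ and the characteristic is not $2$, $3$ or $5$, then $d\le45$ (Theorem \ref{thm-45}).
\end{itemize}

As in \cite{EP}, we organize the argument around the least degree of a hypersurface containing $X$. Section 2 gives characteristic-free forms of the classical estimates for this degree. The main new ingredient is in Section 3. It is a sharp lower bound for $K^2$ that depends only on a hyperplane section of the surface, and it comes from a Hodge type inequality for divisors that need not be nef. In Section 4 we deduce boundedness. In Section 5 we study the curves that meet a hyperplane section in many points, and obtain the bound $45$.

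\section{Plane sections and the normal bundle}

We work over an algebraically closed field $k$ of characteristic $p\ge0$. Let $X\subset\PP^{n+2}$ be smooth and irreducible, of dimension $n\ge2$ and degree $d$, with hyperplane class $H$, canonical class $K$ and normal bundle $\cN$. It is \emph{of general type} if $K$ is big.

Let $C\subset\PP^3$ and $\Gamma\subset\PP^2$ be general linear sections of $X$, and let $\pi$ be the genus of $C$. We write $s$ for the least degree of a hypersurface containing $X$, and $\sigma\le s$ for the least degree of a plane curve containing $\Gamma$. Fix a hypersurface $W\supset X$ of degree $s$. It is integral, and so are its general linear sections of positive dimension.

The sheaf $\cI_X(d)$ is globally generated \cite[Theorem 1]{Mu}. So is $\cG=\cN(-1)$, by the Euler sequence. The self-intersection formula says that $c_2(\cN)=dH^2$. Hence
\begin{equation}\label{eq-chern}
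L:=c_1(\cG)=K+(n+1)H\ \text{ is nef},\qquad c_2(\cG)=(d-1)H^2-HL .
\end{equation}
For surfaces the next estimate is due to Ellingsrud and Peskine \cite{EP}.

\begin{lemma}\label{lem-jac}
The hypersurface $W$ is smooth at the generic point of $X$. If $A$ is a product of $n-2$ nef classes on $X$, then $(d-1)H^2A\le s\,HLA$.
\end{lemma}

\begin{proof}
The equation of $W$ is irreducible, so it has a non-zero partial derivative. By minimality of $s$ this derivative does not vanish on $X$. We get a non-zero map $\cG\to\cO_X(s-1)$. On the blow-up of its image ideal, $\cG$ has an invertible quotient $Q$. Here $Q$ is nef and $(s-1)H-Q$ is effective. Therefore
\[
c_2(\cG)A=(L-Q)QA\le LQA\le(s-1)HLA .
\]
Now use \eqref{eq-chern}.
\end{proof}

For a finite scheme $Z\subset\PP^2$ of degree $z$, let $h$ be the first difference of its Hilbert function, and put
\[
g(Z)=\sum_{j\ge1}\Bigl(z-\sum_{i\le j}h(i)\Bigr)=1+\sum_i(i-1)h(i).
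\]
If $Z$ is a general plane section of a reduced curve $Y\subset\PP^3$, let $T_Y$ be the quotient of $I_Z$ by the image of $I_Y$. It has finite length, and summing Hilbert functions gives
\begin{equation}\label{eq-genus}
p_a(Y)=g(Z)-\dim_k T_Y .
\end{equation}
The following lemma is the theory of the numerical character of Gruson and Peskine \cite{GP}. We include the proof to make clear that it needs no uniform position.

\begin{lemma}\label{lem-halphen}
\begin{itemize}
\item[(a)] If $Z$ lies on an integral curve of degree $u$, then $2g(Z)-2\le z(z/u+u-4)$.
\item[(b)] For $Z=\Gamma$ this inequality holds with $u=\sigma$. Moreover $h(i)=i+1$ for $0\le i<\sigma$, and if $i\ge\sigma$ and $0<h(i)<\sigma$, then $h(i+1)<h(i)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We argue over any infinite field. Choose coordinates so that the coordinate ring $B$ of the curve is free over $P=k[x_0,x_1]$ with basis $1,x_2,\dots,x_2^{u-1}$. The ideal of $Z$ in $B$ has depth two. So it is $P$-free of rank $u$, with generators of degrees $n_0\le\dots\le n_{u-1}$.

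We have $n_{j+1}\le n_j+1$. Otherwise the generators of degree at most $n_j$ would span a $P$-module stable under $x_2$, that is, a non-zero ideal of the domain $B$ of rank less than $u$. The Hilbert series gives
\[
z=\sum_j(n_j-j),\qquad 2g(Z)-2=\sum_j(n_j^2-j^2)-3z .
\]
Since $|n_i-n_j|\le|i-j|$, the variance of the $n_j$ is at most that of $0,\dots,u-1$. Thus $\sum(n_j^2-j^2)\le z(z/u+u-1)$, which proves (a).

(b) We may compute $h$ on the generic plane, over the function field of the Grassmannian. There $\Gamma$ is an integral scheme, so a curve of least degree through it is integral. Apply the above with $u=\sigma$. Now all $n_j\ge\sigma$, and $h(i)=\#\{j:n_j>i\}$ for $i\ge\sigma$. The last claim follows because the $n_j$ have no gaps.
\end{proof}

In particular,
\begin{equation}\label{eq-halphen}
2\pi-2\le d\,(d/u+u-4)\qquad\text{for }u=s\text{ and for }u=\sigma .
\end{equation}
Next we compare $s$ and $\sigma$. Part (b) below is a weak form of Laudal's lemma \cite{La}, and its treatment of Frobenius follows an idea of Bonacini \cite{Bo}.

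\begin{lemma}\label{lem-lift}
We have $s=\sigma$ in each of the following cases:
\begin{itemize}
\item[(a)] $d>(n+2)^2\sigma^2$;
\item[(b)] $d>\sigma(\sigma+1)$, and $p=0$ or $p>\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Induction on hyperplane sections gives $h^0(\cO_X(t))\le d\binom{t+n}{n}$. Comparing with $\binom{t+n+2}{n+2}$ we find $s\le(n+2)\sqrt d$. If $s>\sigma$, then B\'ezout's theorem on the plane section of $W$ gives $d\le s\sigma$, contrary to the hypothesis.

(b) It suffices to lift one dimension at a time. So let $Y\subset\PP^N$, $N\ge3$, be integral of codimension two and degree $d$, and suppose that its general hyperplane section lies on a hypersurface of degree $\sigma$ in the hyperplane.

The bigraded ring $B=k[x,\xi]/(\sum x_i\xi_i)$ of the point-hyperplane incidence variety is factorial. The preimage $\widetilde Y$ of $Y$ in that variety is integral and dominates the dual space. Hence some bihomogeneous prime element $F\in B$ vanishes on $\widetilde Y$ and has bidegree $(u,b)$ with $1\le u\le\sigma$.

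The derivations $D_{ij}=x_i\partial/\partial\xi_j-x_j\partial/\partial\xi_i$ of $B$ preserve the ideal of $\widetilde Y$. Since $d>u(u+1)$, B\'ezout's theorem on the generic hyperplane shows that $F$ divides $D_{ij}F$ in $B\otimes_{k[\xi]}k(\xi)$. As $F$ is prime, it does so in $B$. But $D_{ij}F$ has smaller $\xi$-degree, so $D_{ij}F=0$. Thus for each $x$ the polynomial $F(x,\cdot)$ on $x^\perp$ has zero differential.

If $b=0$ we are done. Otherwise $p>0$ and $b=pc$. Let $\cQ=T_{\PP^N}(-1)$. Then $F$ is a section of the subbundle $S^c(\mathrm{Fr}^*\cQ)(u)$ of $S^b(\cQ)(u)$. There is an exact sequence of bundles
\[
0\to\cO(u-p)\otimes S^{c-1}k^{N+1}\to\cO(u)\otimes S^ck^{N+1}\to S^c(\mathrm{Fr}^*\cQ)(u)\to0 .
\]
As $H^1(\cO(u-p))=0$, the section $F$ lifts to a non-zero vector of forms of degree $u$. Since $F|_Y=0$ and $H^0(\cO_Y(u-p))=0$, these forms vanish on $Y$.
\end{proof}

\section{A lower bound for $K^2$}

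In this section $X$ is a surface. Put
\[
a=\frac ds+s-5,\qquad \nu=ad-HK .
\]
For a complete intersection on $W$ one has $K=aH$ and $\nu=0$. In general, since $2\pi-2=HK+d$, inequality \eqref{eq-halphen} and Lemma \ref{lem-jac} give
\begin{equation}\label{eq-nu}
0\le\nu\le\frac{(s-1)^2}{s}\,d .
\end{equation}

Blow up $\PP^4$ along $X$, with exceptional divisor $E$. The strict transform $V$ of $W$ is integral, and it has class $sH-E$ by Lemma \ref{lem-jac}. The preimage of a general hyperplane $\Lambda$ is the blow-up of $\Lambda$ along $C$. It cuts $V$ in the strict transform $\Sigma$ of $W\cap\Lambda$, which is an integral surface.

\begin{theorem}\label{thm-K2}
Let $r>d/s$ be a rational number such that $rH-E$ is nef on $\Sigma$. Then
\[
K^2\ \ge\ a^2d-(2a+r-s)\,\nu-\frac{\nu^2}{rs-d}.
\]
\end{theorem}

The nefness hypothesis holds for all $r\ge d$, because $\cI_X(d)$ is globally generated. If $rH-E$ were nef on all of $V$, the theorem would follow from the Khovanskii--Teissier inequality. In Section 5 we will have no control over isolated multisecant curves of $X$, so we need the following extension of that inequality.

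\begin{lemma}\label{lem-hodge}
Let $V$ be an integral projective threefold, $H$ a nef Cartier divisor, and $\Sigma\in|H|$ an integral surface. Let $M$ be a $\mathbb Q$-Cartier divisor such that $M|_\Sigma$ is ample, $MH^2>0$, and $M+cH$ is ample for some integer $c\ge0$. Then
\[
M^3\le\frac{(M^2H)^2}{MH^2}.
\]
\end{lemma}

\begin{proof}
After scaling, $M$ is Cartier and very ample on $\Sigma$. Choose an integral curve $A\subset\Sigma$ in its linear system. Put $v=M^2H$ and $w=MH^2$. A line bundle $G$ on $\Sigma$ with $GA=e$ satisfies
\[
h^0(\Sigma,G)\le\sum_{i\ge0}h^0(A,G-iA)\le\sum_{i\ge0}(e-iv+1)_+\le\frac{(e+v+1)_+^2}{2v},
\]
where $x_+=\max(x,0)$. Filtering by the order of vanishing along $\Sigma$, we get
\[
h^0(V,mM)\le\sum_{j\ge0}\frac{(mv-jw+v+1)_+^2}{2v}=\frac{v^2}{6w}\,m^3+O(m^2).
\]

By Fujita's vanishing theorem \cite{Fu}, which holds in all characteristics, for $m\gg0$ we have $H^1(\Sigma,mM+jH)=0$ for every $j\ge0$. So the maps
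\[
H^2(V,mM+(j-1)H)\to H^2(V,mM+jH)
\]
are injective. For $j=mc$ the target is zero by Serre's theorem. Hence $H^2(V,mM)=0$, and $\chi(V,mM)\le h^0(V,mM)$. Since $\chi(V,mM)=M^3m^3/6+O(m^2)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-K2}]
On the blow-up of $\PP^4$ we have
\[
H^3E=0,\quad H^2E^2=-d,\quad HE^3=-HK-5d,\quad E^4=d^2-(K+5H)^2 .
\]
Put $\Delta=E-(d/s)H$. Multiplying by $sH-E$, we obtain the following intersection numbers on $V$:
\[
H^3=s,\quad H^2\Delta=0,\quad H\Delta^2=-\nu,\quad \Delta^3=K^2-a^2d+(2a+d/s-s)\nu .
\]
Let $\tau=r-d/s$ and $M=rH-E=\tau H-\Delta$. Then
\[
MH^2=s\tau,\qquad M^2H=s\tau^2-\nu,\qquad M^3=s\tau^3-3\tau\nu-\Delta^3 .
\]
The divisor $M+cH$ is ample for large $c$, and $M$ is nef on $\Sigma$. So $M+\varepsilon H$ is ample on $\Sigma$ for all $\varepsilon>0$. Apply Lemma \ref{lem-hodge} to it and let $\varepsilon\to0$. The result is $\Delta^3\ge-\tau\nu-\nu^2/(s\tau)$, which is the assertion.
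\end{proof}

\begin{example}
Equality holds for complete intersections. It also holds for the cubic scroll, where $(d,s,r,\nu)=(3,2,2,\frac12)$ and $K^2=8$, and for the Castelnuovo surface, where $(d,s,r,\nu)=(5,2,3,\frac12)$ and $K^2=1$.
\end{example}

\section{Boundedness in every characteristic}

We can now answer Question 1. The case $n\ge4$ is easy, and we include it for completeness.

\begin{theorem}\label{thm-all}
Let $X\subset\PP^{n+2}$ be smooth and not of general type, in any characteristic. If $n=2$ or $3$, then $d\le1225$. If $n\ge4$, then $d\le n^2+3n+3$. In particular, for each $n\ge2$ these varieties have only finitely many Hilbert polynomials, all characteristics taken together.
\end{theorem}

For a surface we write $\chi=\chi(\cO_X)$ and $\delta=6\chi-K^2$. By Noether's formula, $2\delta=c_2(X)-K^2$. The identity $c_2(\cN)=d^2$ is then the double point formula
\begin{equation}\label{eq-dp}
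5HK=d^2-10d+2\delta,\qquad\text{that is,}\qquad 10(\pi-1)=d^2-5d+2\delta .
\end{equation}

\begin{proof}
We begin with an observation for $n\le3$ and $d>1225$:
\begin{equation}\label{eq-seven}
\text{if }\ 2\pi-2>d\,(d/8+4),\ \text{ then }\ s\le7 .
\end{equation}
Indeed, $\sigma\le\sqrt{2d}\le d/8$. If $\sigma\ge8$, then $d/\sigma+\sigma\le d/8+8$, which contradicts \eqref{eq-halphen}. So $\sigma\le7$, and Lemma \ref{lem-lift}(a) applies.

\smallskip
\noindent\underline{Case $n=2$}. Suppose $d>1225$. By the classification of surfaces \cite{BM} we have $K^2\le9$. The weak Lefschetz theorem gives $b_1(X)\le2\pi$ for the $\ell$-adic Betti number, so $c_2(X)\ge3-4\pi$. Hence $2\delta\ge-6-4\pi$, and \eqref{eq-dp} yields $14\pi\ge d^2-5d+4$. By \eqref{eq-seven}, $s\le7$.

It follows that $a\ge d/7>175$, and $\nu\le6d$ by \eqref{eq-nu}. Theorem \ref{thm-K2} with $r=2d$ gives
\[
K^2/d\ge a^2-6(2a+2d)-36\ge a^2-96a-36>9,
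\]
a contradiction.

\smallskip
\noindent\underline{Case $n=3$}. Suppose $d>1225$. Put $a_i=L^iH^{3-i}$, $x=a_1/d$ and $y=a_2/a_1$, noting that $a_1>0$ by Lemma \ref{lem-jac}. The Hodge index theorem gives $y\le x$.

Siu's criterion says that a difference $A-B$ of nef divisors on a threefold is big if $A^3>3A^2B$; see \cite[Theorem 2.2.15]{Laz}, whose proof is characteristic-free. Since $K=L-4H$ is not big,
\begin{equation}\label{eq-siu}
a_3\le12a_2 .
\end{equation}
As in \cite{BOSS}, we use that the Segre classes of the globally generated bundle $\cG$ are non-negative. Thus $L^3\ge2Lc_2(\cG)$, which reads $a_3\ge2(d-1)a_1-2a_2$. Together with \eqref{eq-siu} this gives
\[
x\ge y\ge(d-1)/7\ge175 .
\]
Since $2\pi-2=d(x-2)$, we get $s\le7$ from \eqref{eq-seven}. Now \eqref{eq-halphen} gives $x\le d/s+s-2\le d-1$, while Lemma \ref{lem-jac} with $A=L$ gives $y\ge(d-1)/s$. Therefore $\varepsilon=x-y$ lies between $0$ and $6$.

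Put $D=2d-2\le14x$. The class $M=DH-L=c_1(\cN^\vee(d))$ is nef, so $(L^2M)(H^2M)\le(LHM)^2$. Written out, this is
\[
\frac{a_3}{a_1}\ge Dy-\frac{x(D-y)^2}{D-x}=x^2-D\varepsilon-2x\varepsilon-\frac{x\varepsilon^2}{D-x}\ge x(x-97).
\]
But $a_3/a_1\le12x$ by \eqref{eq-siu}. Hence $x\le109$, a contradiction.

\smallskip
\noindent\underline{Case $n\ge4$}. Put $x=LH^{n-1}/d$. The self-intersection formula applied to $L$ gives $dH^2L=dxH^3$. Hence $L-xH$ has zero product with $H^{n-1}$, and its square has zero product with $H^{n-2}$. By the Hodge index theorem it is numerically trivial. As $K$ is not big, $x\le n+1$. The Segre inequality $(L^2-c_2(\cG))H^{n-2}\ge0$ gives $d\le x^2+x+1\le n^2+3n+3$.

\smallskip
Finally, $X$ is cut out as a scheme by forms of degree $d$. For fixed $n$ and bounded $d$, all such $X$ are therefore geometric fibers of one projective family of finite type over $\mathbb Z$. This proves the last claim.
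\end{proof}

\section{Surfaces in $\PP^4$}

We turn to Question 2.

\begin{theorem}\label{thm-45}
Assume $p=0$ or $p\ge7$. Then every smooth surface in $\PP^4$ of degree at least $46$ is of general type.
\end{theorem}

For the rest of this section we suppose that $X$ is a counterexample. Then $s\ge2$. We first record what the classification of surfaces says about $X$, and then treat the ranges $s\le10$ and $s\ge11$ by different methods.

\begin{lemma}\label{lem-class}
We have $K^2\le0$ and $\delta\ge0$.
\end{lemma}

\begin{proof}
In Kodaira dimension $0$ or $1$ we have $K^2\le0$ and $\chi\ge0$, as there are no quasi-elliptic fibrations when $p\ne2,3$ \cite{BM}. For an irrational ruled surface, $K^2\le8\chi\le0$. If $X$ is rational, then $\delta\ge-3$, so $HK>0$ by \eqref{eq-dp}. Then $-K$ is not effective, and Riemann--Roch gives $K^2<0$.
\end{proof}

\noindent\textbf{Surfaces on a hypersurface of degree at most ten}
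\smallskip

By \eqref{eq-dp} and Lemma \ref{lem-class},
\[
\nu\le d\Bigl(s-3-\frac{(s-5)d}{5s}\Bigr).
\]
We use this when $s\ge5$, and \eqref{eq-nu} when $s\le4$. Since $d\ge46$, we get $\nu\le c_sd$ with $c_s$ as in the table below. The table also defines numbers $\rho_s$. Its last row will be used in the proof of Proposition \ref{prop-small}.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccc}
s&2&3&4&5&6&7&8&9&10\\\hline
c_s&\frac12&\frac43&\frac94&2&\frac32&\frac32&\frac85&2&\frac{12}5\\
\rho_s&1&1&\frac{13}{20}&\frac35&\frac35&\frac35&\frac35&\frac35&\frac35\\
\psi_s(46)\ge&357&84&1.5&0.64&15&16&16&8&2.6
\end{array}
\]
We will apply Theorem \ref{thm-K2} with $r=\rho_sd$. To check its hypothesis, we place $X$ in a complete intersection and examine the residual surface.

\begin{lemma}\label{lem-link}
If $4\le s\le10$, then $X$ lies on a hypersurface $W'\not\supset W$ of degree $t=\lfloor3d/5\rfloor$.
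\end{lemma}

\begin{proof}
It is enough to show that $h^0(\cO_W(t))>h^0(\cO_X(t))$. Since $s\ge4$,
\[
h^0(\cO_W(t))\ge\binom{t+4}4-\binom t4=1+\sum_{j=1}^t(2j^2+2).
\]
Put $g=(d^2-5d)/10<\pi$. The theorems of Riemann--Roch and Clifford give $h^0(\cO_C(j))\le1+jd-g+(g-jd/2)_+$. Hence
\[
h^0(\cO_X(t))\le\sum_{j=0}^th^0(\cO_C(j))\le1+t+\frac{dt(t+1)}2-tg+\frac{g^2}d .
\]
The difference of the two bounds, divided by $t$, is at least
\[
\frac{(t+1)(4t+2-3d)}6+g\Bigl(1-\frac g{td}\Bigr).
\]
We have $t\ge(3d-4)/5$. In this range the first term increases with $t$, and $g/(td)\le1/6$. So the expression is at least
\[
-\frac{(3d+1)(d+2)}{50}+\frac{d^2-5d}{12}=\frac{7d^2-167d-12}{300}>0. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem-nef}
If $2\le s\le10$ and $r=\rho_sd$, then $rH-E$ is nef on $\Sigma$.
\end{lemma}

\begin{proof}
For $s\le3$ we have $r=d$, so assume $s\ge4$. Then
\begin{equation}\label{eq-HK}
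HK\le ad\le d^2/4-d .
\end{equation}
On the exceptional divisor over $C$, the class $rH-E$ is the tautological class of the $\mathbb Q$-twisted bundle
\[
\cN^\vee(r)|_C=\cG|_C\otimes\cO_C((r-4)H-K).
\]
This bundle is nef, since $(r-4)d\ge HK$ by \eqref{eq-HK}.

It remains to consider the strict transform $\widetilde Y$ of an integral curve $Y\ne C$ on $W\cap\Lambda$. Put $y=\deg Y$ and $m=E\widetilde Y$, and suppose that $m>ry$. Then $m>ty$, so $Y$ lies on the hypersurface $W'$ of Lemma \ref{lem-link}. As $\Lambda$ is general, $Y$ is the hyperplane section of a component of $W\cap W'$ other than $X$. In particular,
\[
y\le st-d\le y_1:=(3s/5-1)d .
\]
If $\ell$ is the length of $C\cap Y$, then comparing $\cO_Y$ with its normalization gives $m\le\ell+p_a(Y)$, with $m=\ell$ when $Y$ is smooth. We distinguish three cases.

\smallskip
\noindent\underline{Case 1}: $y=1$. Then $Y$ is a general line in one of the finitely many planes $\Pi\subset W\cap W'$. So the one-dimensional part of $X\cap\Pi$, with embedded points removed, is a plane curve $P$ of degree $m$. The hyperplanes through $\Pi$ cut out divisors $P+R$ on $X$, where $R$ moves in a pencil without fixed components. Thus $P^2=m-PR\le m$, and adjunction gives $KP\ge m(m-4)$. Since $K+3H$ is nef, $KR\ge-3(d-m)$. As $m>3d/5$,
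\[
HK\ge m^2-m-3d>\tfrac9{25}d^2-\tfrac{18}5d .
\]
This contradicts \eqref{eq-HK}.

\smallskip
\noindent\underline{Case 2}: $y=2$. The plane of $Y$ does not contain $C$, so $m\le d<2r$, a contradiction.

\smallskip
\noindent\underline{Case 3}: $y\ge3$. We have $p_a(C\cup Y)=\pi+p_a(Y)+\ell-1\ge\pi+m-1$. Apply \eqref{eq-genus} and Lemma \ref{lem-halphen}(a) to $C\cup Y$, with $u=s$. Since $2\pi-2=d(d/s+s-4)-\nu$, we obtain
\[
\frac my\le\varphi(y):=\frac{1+\nu/2}{y}+\frac ds+\frac{s-4}2+\frac y{2s}.
\]
The function $\varphi$ is convex, so it suffices to bound it at $3$ and at $y_1$. From the table,
\[
\varphi(3)\le
\begin{cases}
5d/8+1&\text{if }s=4,\\
8d/15+2&\text{if }s=5,\\
d/2+4&\text{if }6\le s\le10.
\end{cases}
\]
Also $y_1\ge7d/5$ and $\nu\le12d/5$, so
\[
\varphi(y_1)\le1+\frac d{2s}+3+\frac{3d}{10}\le\frac{17d}{40}+4 .
\]
For $d\ge46$ all these bounds are at most $r$. This contradicts $m>ry$.
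\end{proof}

\begin{proposition}\label{prop-small}
The case $s\le10$ does not occur.
\end{proposition}

\begin{proof}
Theorem \ref{thm-K2} and Lemma \ref{lem-nef} give $K^2\ge d\,\psi_s(d)$, where
\[
\psi_s(d)=a^2-(2a+\rho_sd-s)c_s-\frac{c_s^2}{s\rho_s-1},\qquad a=\frac ds+s-5 .
\]
This is a convex quadratic function of $d$. Its derivative $2a/s-(2/s+\rho_s)c_s$ is non-negative at $d=46$ for every column of the table, and the last row shows that $\psi_s(46)>0$. For instance, $\psi_5(46)=84.64-82-2$. Hence $K^2>0$, contrary to Lemma \ref{lem-class}.
\end{proof}

\noindent\textbf{Surfaces on no hypersurface of degree ten}
\smallskip

Here we estimate $h^1(\cO_X(10))$ from both sides. The upper bound uses the module $T_C$ of \eqref{eq-genus}, whose length is the number of sporadic zeros in the language of \cite{BF}.

\begin{proposition}\label{prop-large}
The case $s\ge11$ does not occur.
\end{proposition}

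\begin{proof}
Assume $s\ge11$. Then $h^0(\cO_X(10))\ge\binom{14}4=1001$. We have $\chi(\cO_X(10))=\chi+50d-5HK$, and $\chi\le\delta/6$ by Lemma \ref{lem-class}. So \eqref{eq-dp} gives
\begin{equation}\label{eq-lower}
h^1(\cO_X(10))\ge d^2-60d+1001+\tfrac{11}6\delta .
\end{equation}

For the upper bound, note that $\sigma\ge7$ by Lemma \ref{lem-lift}(b). We compare the function $h$ of $\Gamma$ with the extremal one, as in \cite{GP}. Write $d=7b-q$ with $0\le q\le6$. Let $h^*$ be obtained from the sequence $\min(i+1,7,b+6-i)$, $0\le i\le b+5$, by lowering each of its last $q$ terms by one. Both $h$ and $h^*$ have sum $d$.

Suppose that $i$ is the first index with $h(i)<h^*(i)$. Then $i\ge\sigma$ and $h(i)<\sigma$, so from there on $h$ decreases strictly until it reaches zero, by Lemma \ref{lem-halphen}(b). On the other hand, $h^*$ drops by at most one at each step, except for at most one drop by two. Hence $h(j)\le h^*(j)$ for all $j\ge i$. It follows that every partial sum of $h$ is at least the corresponding partial sum of $h^*$. Consequently $h(i)=0$ for $i>e:=\lfloor d/7\rfloor+5$, and
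\begin{equation}\label{eq-G7}
g(\Gamma)-1\le\frac{d^2}{14}+\frac{3d}2-\frac{3q(7-q)}7 .
\end{equation}

Put $\gamma=\dim T_C=g(\Gamma)-\pi$, and let $j_1\le\dots\le j_\gamma$ be the degrees of a homogeneous basis of $T_C$. The ideal $I_\Gamma$ is generated in degrees at most $e+1$, and hence so is $T_C$. Thus, from degree $e+1$ on, once $T_C$ vanishes it remains zero. This gives $j_i\le e+i$.

Now $(T_C)_j$ is the kernel of $H^1(\cI_C(j-1))\to H^1(\cI_C(j))$. Therefore $h^1(\cI_C(l))\le\#\{i:j_i>l\}$. The exact sequences
\[
H^1(\cI_C(l))\to H^2(\cI_X(l-1))\to H^2(\cI_X(l))
\]
and the inequality $e\ge11$ then show that
\begin{equation}\label{eq-upper}
h^1(\cO_X(10))=h^2(\cI_X(10))\le\sum_i(j_i-11)_+\le\gamma(e-11)+\binom{\gamma+1}2 .
\end{equation}

For $d\le49$, the relations \eqref{eq-dp} and \eqref{eq-G7} give the following values. When $d=49$, we use that \eqref{eq-dp} forces $\delta\equiv2\pmod5$, so that $\delta\ge2$.
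\[
\begin{array}{c|cccccc}
d&g(\Gamma)-1\le&\pi-1\ge&\gamma\le&e&\text{upper bound}&\text{lower bound}\\\hline
46&215&189&26&11&351&357\\
47&224&198&26&11&351&390\\
48&234&207&27&11&378&425\\
49&245&216&29&12&464&466
\end{array}
\]
In each row \eqref{eq-upper} contradicts \eqref{eq-lower}. For $d\ge50$ we have $\gamma\le2d-d^2/35<29$. So the right side of \eqref{eq-upper} is at most
\[
28(d/7-6)+406=4d+238<d^2-60d+1001,
\]
and we again contradict \eqref{eq-lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-45}]
Propositions \ref{prop-small} and \ref{prop-large} together exclude every value of $s$.
\end{proof}

\section{Conclusion}

Question 1 has an affirmative answer. In each dimension $n\ge2$, the smooth codimension two varieties that are not of general type form a bounded family over $\mathbb Z$. In particular the conjecture of Hartshorne and Lichtenbaum holds in every characteristic.

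For Question 2 we have lowered the bound to $45$. The assumption on the characteristic entered at two points only: to exclude quasi-elliptic surfaces in Lemma \ref{lem-class}, and to lift curves of degree at most six in Proposition \ref{prop-large}. We do not know whether $45$ is also a bound in characteristics $2$, $3$ and $5$. Nor have we determined the optimal bound, and it remains open whether a smooth surface in $\PP^4$ that is not of general type can have degree between $16$ and $45$.

\end{document}
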